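# Walls and Fins: Coloring Polyhedra with Convex Faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The faces of a convex polyhedron can be colored with four colors. We consider polyhedra of higher genus in $\mathbb R^3$ whose faces are still convex polygons, and prove that no fixed number of colors is enough for them. This settles a problem going back to Barnette and Thomassen. The obstruction can have arbitrarily large girth, and in genus $g$ as many as $(\log\log g)^{1-o(1)}$ colors can be necessary.

We also construct a toroidal polyhedron that needs five colors, which is the maximum for the torus. In the other direction, we show that a surface made of $n$ convex polygons has $O(n^{3/2})$ adjacent pairs, improving the bound $O(n^{9/5})$ of Arseneva et al. Consequently $O(g^{1/3})$ colors suffice in genus $g$.

**Keywords:** Polyhedral surfaces, contact graphs, map coloring, girth

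## 1 Introduction

Map coloring on surfaces is well understood when countries may have arbitrary shapes. On the orientable surface of genus $g$, the number of colors needed is $\lfloor (7+\sqrt{1+48g})/2\rfloor$, see [13]. On the sphere it makes no difference if the countries are required to be flat convex polygons in space. On other surfaces it does. Barnette [2] proved that a toroidal polyhedron with convex faces never needs seven colors and asked whether four are always enough, see also [9, Chapter 3]. Thomassen [15, p. 98] observed that in any genus no five convex faces are pairwise adjacent. The problem remained whether some constant number of colors works for every genus. Arseneva et al. [1] recalled this problem in their study of adjacency graphs of convex polygons. They proved that these graphs exclude $K_{5,81}$ and hence have $O(n^{9/5})$ edges, which yields colorings with $O(g^{4/9})$ colors. We know of no earlier example that needs more than four colors.

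In this paper a *panel* is a two-dimensional convex polygon in $\mathbb R^3$. Its vertices and edges as a polytope are its *corners* and *sides*. A *panel system* is a finite set of panels in which any two are disjoint or meet in a common corner or a common side, and no side belongs to three panels. Two panels are *adjacent* if they share a side, and this defines the *adjacency graph*. A panel system is *proper* if adjacent panels are never coplanar. A *polyhedron* is a proper panel system whose union is a closed connected surface. Let $\chi(g)$ be the largest chromatic number of the adjacency graph of a polyhedron of genus at most $g$.

Our construction resembles the patching method of Felsner, Knauer and Ueckerdt [6], who represent 3-colorable planar graphs by touching axis-aligned rectangles. They insert a shrunken copy of one representation into a corner of another. The large rectangles at that corner gain new neighbors, and nothing else changes. Degenerate contacts are repaired by a final perturbation. Axis-aligned rectangles have only three directions, so their touching graphs stay 3-colorable. We patch affine copies instead, and let the direction of the large panels change from round to round. Then every round can force a new color.

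**Results and Organization of the Paper.** In Section 2 we show how to complete a panel system to a polyhedron. We also introduce *roofs*, the panel systems that keep corners available for patching. In Section 3 we use them to prove that $\chi(g)$ is unbounded.

**Theorem 1.** *For all $k$ and $\ell$ there is a polyhedron whose adjacency graph has an induced subgraph of chromatic number at least $k$ and girth at least $\ell$. Moreover,*
$$\chi(g)=\Omega\!\left(\frac{\log\log g}{(\log\log\log g)^2}\right).$$

In Section 4 we patch three fins into the corners of a square frame. This answers the question for the torus.

**Theorem 2.** *There is a toroidal polyhedron whose faces cannot be colored with four colors. In fact, $\chi(1)=5$.*

In Section 5 we improve the upper bounds mentioned above.

**Theorem 3.** *The adjacency graph of a system of $n$ panels has $O(n^{3/2})$ edges. Moreover, $\chi(g)=O(g^{1/3})$.*

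## 2 Types of Panel Systems and Questions of Completion

We first record a known consequence of convexity, see [1, 15].

**Observation 1.** *If $P$ and $Q$ are adjacent and not coplanar, then $Q$ meets the plane of $P$ only in the common side and lies in one of the two closed halfspaces of this plane. If $P,Q,R$ are pairwise adjacent in a proper system, then $Q$ and $R$ lie in the same halfspace.*

*Proof.* The two planes meet in the line through the common side, and this line supports $Q$. If $Q$ and $R$ were in opposite halfspaces, their common side would lie in the plane of $P$. It would then belong to all three panels. □

The next proposition allows us to specify only those faces that matter for the coloring.

**Proposition 4.** *Let $\mathcal P$ be a proper panel system contained in a closed connected piecewise linear surface $\Sigma\subset\mathbb R^3$. Then the adjacency graph of $\mathcal P$ is an induced subgraph of the adjacency graph of a polyhedron homeomorphic to $\Sigma$.*

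*Proof.* On every shared side mark the two points that divide it into thirds. On every other side mark the midpoint. For $P\in\mathcal P$ let $P'$ be the convex hull of the marked points of $P$. The panels $P'$ have the same adjacency graph as $\mathcal P$. Each $P$ is the union of $P'$ and one *corner triangle* at each of its corners. Every side of $P'$ is the middle third of a shared side or the base of a corner triangle.

Triangulate $\Sigma$ so that every $P\in\mathcal P$ is a union of triangles and all marked points are vertices. Keep the triangles outside the panels. Triangulate each corner triangle anew, by joining an interior point to all vertices on its two legs. The base is not subdivided, so these triangles and the panels $P'$ form a panel system with union $\Sigma$.

Finally, split every triangle other than the panels $P'$ into three at its centroid, and move the centroids slightly, one after the other. Small moves keep the surface embedded. Choose each new position outside the plane of the original triangle and outside the planes of the three faces across its sides. Then no two adjacent faces are coplanar. □

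The *shadow* of a set is its image under $(x,y,z)\mapsto(x,y)$. A panel is *vertical* if its shadow is a segment. A *roof* is a proper panel system with the following properties.

- **(R1)** Two panels that meet are adjacent, and no point lies in three panels.
- **(R2)** No panel is vertical. The shadows of adjacent panels lie on opposite sides of the line through the shadow of their common side.
- **(R3)** On every panel the coordinate $x$ is maximal at a single corner, the *tip*. The shadow of the tip lies in the shadow of no other panel.

Shadows of non-adjacent panels may overlap. Every subset of a roof is a roof.

**Corollary 5.** *If a connected graph $(V,E)$ is the adjacency graph of a roof, then it is an induced subgraph of the adjacency graph of a polyhedron of genus $|E|-|V|+1$.*

*Proof.* By (R1) the union $F$ of the panels is a compact connected surface with nonempty boundary and Euler characteristic $|V|-|E|$. By (R2) the projection to the $xy$-plane is locally injective on $F$. By compactness, the map $(p,t)\mapsto p+(0,0,t)$ embeds $F\times[0,\varepsilon]$ for small $\varepsilon>0$. The boundary of the image is a closed connected piecewise linear surface. It contains $F$ and has Euler characteristic $2(|V|-|E|)$. Now apply Proposition 4. □

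## 3 Polyhedra of Large Chromatic Number

This section is devoted to our main result.

**Theorem 1.** *For all $k$ and $\ell$ there is a polyhedron whose adjacency graph has an induced subgraph of chromatic number at least $k$ and girth at least $\ell$. Moreover, $\chi(g)=\Omega(\log\log g/(\log\log\log g)^2)$.*

All the geometry is in Proposition 6, which patches many copies of a roof to a family of parallel walls and produces a roof again. We then choose the walls in two ways. A Ramsey theorem gives large girth (Section 3.2), and a random choice gives the bound in terms of the genus (Section 3.3).

### 3.1 Patching Roofs to Walls

Let $\mathcal R=\{P_v: v\in V\}$ be a roof with adjacency graph $G$, and let $x_v$ be the $x$-coordinate of the tip of $P_v$. For $\delta>0$ call $P_v\cap\{x\ge x_v-\delta\}$ the *cap* of $P_v$. Fix $\delta$ so small that each cap contains no corner besides the tip, and its shadow meets the shadow of no other panel. Put $J_v=(x_v-\delta,x_v)$.

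A tuple $e\in\mathbb R^V$ *fits* $\mathcal R$ if its entries are distinct and there are $\lambda>0$ and $\kappa\in\mathbb R$ with $\lambda e_v+\kappa\in J_v$ for all $v$.

Let $X\subset\mathbb R$ be finite, and let $\mathcal E=(e^1,\dots,e^M)$ be a list of tuples in $X^V$. The graph $G[X,\mathcal E]$ consists of the independent set $X$ and disjoint copies $G^1,\dots,G^M$ of $G$, where the vertex $v$ of $G^m$ is joined to $e^m_v$.

**Proposition 6.** *If all tuples in $\mathcal E$ fit $\mathcal R$, then $G[X,\mathcal E]$ is the adjacency graph of a roof.*

*Proof.* Fix $\eta>0$ so small that on every $P_v$ the function $\varphi=x+\eta y$ is maximal only at the tip.

*Cutting the copies.* For each $m$ take a copy $\mathcal R^m=\{P^m_v\}$ of $\mathcal R$, scaled by a positive factor and translated, such that the plane $x=e^m_v$ crosses the relative interior of the cap of $P^m_v$ for every $v$. This is possible because $e^m$ fits. Choose $L$ large, and translate the copies in the $y$-direction so that $\mathcal R^m$ lies in the slab $|y-mL|<L/2$.

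The plane $x=e^m_v$ meets $P^m_v$ in a segment $ab$. Since the panel is not vertical, we may assume $y(a)<y(b)$. Let $c$ be the midpoint of $ab$, so that $\varphi(b)>\varphi(c)$. The point $b$ lies on a side that starts at the tip. On this side choose $b'$ slightly farther from the tip than $b$, such that
$$b' \text{ lies in the cap},\qquad \varphi(b')>\varphi(c),\qquad x(b')\notin X.$$
Cut the panel along $ac$ and $cb'$, and discard the piece containing the tip. We keep the name $P^m_v$ for the remaining convex polygon. No shared side has changed.

The new panel lies in $\{x\le e^m_v\}$ and meets the plane $x=e^m_v$ exactly in the side $\sigma^m_v=ac$. The function $\varphi$ decreases along both sides leaving $b'$, so $b'$ is its only maximum on the panel.

*Flattening the copies.* The affine function $\tau_m(y)=y^2-(y-mL)^2$ describes the tangent of the parabola $z=y^2$ at $y=mL$. For $\varepsilon\ge0$ apply to $\mathcal R^m$ the affine map
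$$(x,y,z)\mapsto(x,\;y,\;\tau_m(y)+\varepsilon z),$$
again keeping all names. The map does not change shadows, and it is invertible for $\varepsilon>0$.

*Erecting the walls.* For $t\in X$ let the *wall* $W_t$ be the convex hull of all sides $\sigma^m_v$ with $e^m_v=t$ and of the three points $(t,y,y^2)$ with $y\in\{(M+1)L,(M+2)L,(M+3)L\}$. It is a panel in the plane $x=t$. In particular, the walls are pairwise disjoint.

**Claim 1.** *For small $\varepsilon>0$ the following holds. If $e^m_v\ne t$, then $W_t\cap P^m_v=\emptyset$. If $e^m_v=t$, then $W_t\cap P^m_v=\sigma^m_v$, this segment is a side of $W_t$, and $W_t$ lies above the line through it.*

*Proof of Claim.* First let $\varepsilon=0$. Then $\mathcal R^m$ lies in the plane $H_m=\{z=\tau_m(y)\}$. A point of another copy $\mathcal R^{m'}$ satisfies
$$z-\tau_m(y)=(y-mL)^2-(y-m'L)^2>0.$$
The three additional points of $W_t$ also lie strictly above $H_m$. Hence $W_t\cap H_m$ is empty if $t$ is not an entry of $e^m$. Otherwise it equals $\sigma^m_v$ for the unique $v$ with $e^m_v=t$. The shadow of $\sigma^m_v$ avoids the shadows of all other panels of $\mathcal R^m$. This gives the asserted disjointness for $\varepsilon=0$. It also shows that all generating points of $W_t$ outside $\sigma^m_v$ lie strictly above the line through $\sigma^m_v$.

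All polygons are compact and depend continuously on $\varepsilon$, so both properties persist for small $\varepsilon>0$. Finally, if $e^m_v=t$, then $\sigma^m_v\subseteq W_t\cap P^m_v\subseteq P^m_v\cap\{x=t\}=\sigma^m_v$. △

Fix such an $\varepsilon$. The copies and the walls form a proper panel system with adjacency graph $G[X,\mathcal E]$, and (R1) holds.

On every panel $\varphi$ has a unique maximum. It is $b'$ for a panel of a copy, and it is the point with $y=(M+3)L$ for a wall. The shadow of this maximum lies in no other shadow. For $b'$ this holds because $b'$ was chosen in the cap with $x(b')\notin X$. For a wall it holds because the point is outside all slabs and the other walls have other $x$-coordinates.

*Tilting the walls.* Apply to the whole system the shear
$$(x,y,z)\mapsto(x+\eta y+\gamma z,\;y,\;z).$$
For $\gamma=0$ the new first coordinate is $\varphi$. So (R3) holds, and (R2) holds within each copy. Both persist for small $\gamma>0$.

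It remains to check (R2) at a side $\sigma=W_t\cap P^m_v$. In the old coordinates, $\sigma$ lies on a line $\{x=t,\ z=\beta y+\beta'\}$. The affine function
$$\psi=(x-t)+\gamma(z-\beta y-\beta')$$
vanishes on $\sigma$ and depends only on the first two new coordinates. By Claim 1 it is positive at all corners of $W_t$ outside $\sigma$. For small $\gamma$ it is negative at all corners of $P^m_v$ outside $\sigma$. Thus the two shadows lie on opposite sides of the shadow of $\sigma$. Since $\gamma>0$, no wall is vertical any more. □

### 3.2 Large Girth

We use the following one-dimensional case of the sparse Gallai–Witt theorem.

**Theorem 7 (Prömel and Voigt [12]).** *Let $T\subset\mathbb Q$ be finite with $|T|\ge3$, and let $k,\ell\in\mathbb N$. There are a finite set $X\subset\mathbb R$ and a family of subsets of $X$ of the form $\lambda T+\kappa$, $\lambda>0$, with two properties. Every $k$-coloring of $X$ makes a member of the family monochromatic. The incidence graph between $X$ and the family has no cycle shorter than $\ell$.*

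*Proof of the first part of Theorem 1.* By induction on $k$ we construct a roof with at least three panels whose adjacency graph has chromatic number at least $k$ and girth at least $\ell$. For $k=1$ take three disjoint triangles in the $xy$-plane, each with a unique rightmost corner.

Let $\mathcal R$ be such a roof for $k$, with graph $G$. Choose distinct rationals $t_v\in J_v$, and apply Theorem 7 to $T=\{t_v:v\in V\}$. Each member $\lambda T+\kappa$ of the family gives a tuple $(\lambda t_v+\kappa)_{v\in V}$ that fits $\mathcal R$. Let $\mathcal E$ be the list of these tuples. By Proposition 6, $G'=G[X,\mathcal E]$ is the adjacency graph of a roof.

In a proper $k$-coloring of $G'$, all entries of some $e^m$ would have the same color. This color would be missing from $G^m$, which is impossible. So $G'$ needs at least $k+1$ colors.

A cycle of $G'$ that avoids $X$ lies in a copy of $G$. Consider a cycle that meets $X$, and contract each of its maximal subpaths inside a copy. Every $t\in X$ has at most one neighbor in each copy. So we obtain a closed walk without backtracking in the incidence graph. Its length is at least $\ell$, and hence so is the length of the cycle. This completes the induction.

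Finally, apply Corollary 5 to a component of largest chromatic number. □

### 3.3 A Bound in Terms of the Genus

The roofs of Section 3.2 are enormous. We get smaller ones by bounding the weight of independent sets.

Let $\mu$ be a probability measure on the vertex set $V$ of a graph $G$, and let $\mathbf p\in[0,1]^V$. Give the vertices independent uniform *labels* in $[0,1]$, and call $v$ *available* if its label is at most $p_v$. Let $\alpha(G,\mu,\mathbf p)$ be the expected maximum measure of an independent set of available vertices. We write $\alpha(G,\mu,p)$ if all entries of $\mathbf p$ equal $p$. Using the same labels for two vectors shows that $\alpha$ is monotone in $\mathbf p$ and that
$$|\alpha(G,\mu,\mathbf p)-\alpha(G,\mu,\mathbf q)|\le\sum_{v}\mu(v)\,|p_v-q_v|. \tag{1}$$
Put $A_j(p)=\frac2j\ln(1+jp)$.

**Lemma 8.** *Let $j\ge1$ and $N\ge2$ be integers, and let $\beta\ge0$. Let $G$ be the adjacency graph of a roof with $n$ panels, and suppose that $\alpha(G,\mu,p)\le A_j(p)+\beta$ for all $p\in[0,1]$. Then there are a roof with at most $(2n)^{2N^2}$ panels and a probability measure $\mu'$ on its adjacency graph $G'$ such that*
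$$\alpha(G',\mu',p)\le A_{j+1}(p)+\beta+4/N\quad\text{for all }p\in[0,1].$$

*Proof.* Let $s=N^2$ and choose distinct numbers $t_v\in J_v$. Identify the word $w\in V^s$ with the number $\sum_{i=1}^s t_{w_i}\varepsilon^{i-1}$. For small $\varepsilon>0$ these numbers are distinct. Let $X$ be the set of all of them, with the product measure $\nu=\mu^{\otimes s}$. Random words will always have independent letters with distribution $\mu$.

Generate a tuple $e$ as follows. Choose $r\in\{0,\dots,s-1\}$ uniformly, and choose a random word $u$ of length $r$. Independently for each $v\in V$ choose a random word $z_v$ of length $s-r-1$, and put $e_v=uvz_v$. After subtracting the contribution of $u$ and dividing by $\varepsilon^r$, the entry $e_v$ becomes $t_v+O(\varepsilon)$. So every possible tuple fits if $\varepsilon$ is small.

For $I\subseteq X$ and $p\in[0,1]$ let $Z(I,p)$ be the largest measure of an independent set of $G$ whose vertices $v$ have label at most $p$ and satisfy $e_v\notin I$. This is a random variable depending on $e$ and the labels.

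**Claim 2.** $\mathbb E\,Z(I,p)\le A_j\big(p(1-\nu(I))\big)+\beta+1/N$.

*Proof of Claim.* For a word $u$ let $\xi(u)$ be the probability that a random extension of $u$ to length $s$ lies in $I$. Along the prefixes of a random word, $\xi$ is a martingale with values in $[0,1]$. The expected squares of its $s$ increments therefore sum to at most $1$. For the random $r$ and $u$ above, the Cauchy–Schwarz inequality gives
$$\mathbb E\sum_v\mu(v)\,|\xi(uv)-\xi(u)|\le s^{-1/2}=1/N.$$
Given $u$, the vertices $v$ satisfy the two conditions in the definition of $Z(I,p)$ independently, with probabilities $p(1-\xi(uv))$. By (1) and the hypothesis,
$$\mathbb E\,Z(I,p)\le \mathbb E\,A_j\big(p(1-\xi(u))\big)+\beta+1/N.$$
The claim follows because $A_j$ is concave and $\mathbb E\,\xi(u)=\nu(I)$. △

Take $M=N^3|X|$ independent tuples, each with its own labels, and let $\bar Z(I,p)$ be the average of the $M$ resulting values. Let $\Delta$ be the maximum of $\bar Z(I,p)-\mathbb E\,Z(I,p)$ over all $I\subseteq X$ and all $p\in\{1/N,2/N,\dots,1\}$. Hoeffding's bound for the maximum of finitely many averages of independent $[0,1]$-valued variables gives
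$$\mathbb E\,\Delta\le\sqrt{\frac{\ln(N2^{|X|})}{2M}}\le\frac1N.$$
Fix a list $\mathcal E$ of tuples for which the expectation of $\Delta$ over the labels alone is at most $1/N$. By Proposition 6, $G'=G[X,\mathcal E]$ is the adjacency graph of a roof. It has $n^{s}(1+N^3n)\le(2n)^{2N^2}$ vertices. Let $\mu'$ be $\nu/(j+1)$ on $X$ and $j\mu/((j+1)M)$ on each copy of $G$.

Let $p\in\{1/N,\dots,1\}$, and give labels to $X$ as well. Let $S$ be an independent set of available vertices of $G'$. Put $I=S\cap X$ and $\theta=\nu(I)$. By Claim 2,
$$
\begin{aligned}
(j+1)\mu'(S)&\le\theta+j\bar Z(I,p)\\
&\le\theta+2\ln(1+jp-jp\theta)+j(\beta+1/N+\Delta)\\
&\le 2\ln(1+jp)+\frac{\theta}{1+jp}+j(\beta+1/N+\Delta).
\end{aligned}
$$
The last step uses $2\ln(1-a)\le-a$ with $a=jp\theta/(1+jp)$.

Now $\theta$ is at most the $\nu$-measure of the available part of $X$, whose expectation is $p$. Also $a\le2\ln(1+a)$ for $a=p/(1+jp)\in[0,1]$. Taking expectations gives
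$$\alpha(G',\mu',p)\le A_{j+1}(p)+\beta+2/N.$$
For any other $p$, round up to the next positive multiple of $1/N$. This costs at most $2/N$, because $A_{j+1}$ has slope at most $2$. □

*Proof of the second part of Theorem 1.* A single panel satisfies the hypothesis of Lemma 8 with $j=1$ and $\beta=0$. For $D\ge2$ apply the lemma $D-1$ times with $N=D^2$. Taking $p=1$, we get a roof in whose adjacency graph every independent set has measure at most $(2\ln(1+D)+4)/D$. Its chromatic number is therefore $\Omega(D/\log D)$.

Each application multiplies $\log_2(2n)$ by at most $3D^4$. So the final number $n$ of panels satisfies $\log\log n=O(D\log D)$. Corollary 5, applied to a component of largest chromatic number, gives a polyhedron of genus at most $n^2$. For a given large $g$ we can thus take $D$ of order $\log\log g/\log\log\log g$. □

### 3.4 Comments on Related Work

The graph operation $G\mapsto G[X,\mathcal E]$ is due to Tutte [5]. Davies [3] combined it with the theorem of Prömel and Voigt to obtain intersection graphs of boxes and of lines with large girth and chromatic number. Davies, Keller, Kleist, Smorodinsky and Walczak [4] developed this approach for tangent circles. Section 3.2 follows their scheme, and Claim 2 is a standard energy increment argument.

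The new ingredient is Proposition 6. A wall needs a separate side for every copy that it touches, and it must avoid all other panels of that copy. Flattening the copies onto different tangent planes of a parabolic cylinder achieves both. The plan of keeping a corner in reserve, patching in copies, and removing degeneracies at the end has a parallel in [6]. Trimming corners and sides is also used in [1]. McMullen, Schulz and Wills [11] gave an earlier inductive construction of polyhedra from copies of smaller ones. It yields hypercubes as adjacency graphs, see [1]. These have unbounded degree but are bipartite.

## 4 Toroidal PolyhedThe genus produced in Section 3 is large. We now show that one handle is enough to force a fifth color.

**Theorem 2.** *There is a toroidal polyhedron whose faces cannot be colored with four colors. In fact, $\chi(1)=5$.*

Let $\Gamma$ be the graph with thirteen vertices $U_0,\dots,U_3$ and $A_i,B_i,C_i$ for $i=1,2,3$, and with the following edges. The vertices $A_i,B_i,C_i$ form a triangle, each of them is adjacent to $U_{i-1}$ and $U_i$, and $U_0$ is adjacent to $U_3$. This graph arises from three copies of $K_5$ by the construction of Hajós [7]. In a 4-coloring, $U_{i-1}$ and $U_i$ would have the same color for $i=1,2,3$, contradicting the edge $U_0U_3$. By Proposition 4, the first assertion of Theorem 2 follows from the next statement.

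**Proposition 9.** *Some piecewise linear torus in $\mathbb R^3$ contains a proper panel system with adjacency graph $\Gamma$.*

*Proof.* Indices are taken modulo 4. Consider the skew quadrilateral with corners
$$p_0=(0,0,0),\quad p_1=(1,0,1),\quad p_2=(1,1,0),\quad p_3=(0,1,1).$$
The shadows $q_i$ of the $p_i$ are the corners of the unit square. Put $(w_0,w_1,w_2,w_3)=(1,6,8,6)$. For $i=1,2,3$ define affine functions $h_i,f_i$ and a vector $d_i$ in the $xy$-plane by the table.

| $i$ | $h_i$ | $f_i$ | $d_i$ |
|---|---|---|---|
| 1 | $x-y$ | $2+4x+3y$ | $(-1,1)$ |
| 2 | $2-x-y$ | $6+x+y$ | $(-1,-1)$ |
| 3 | $y-x$ | $2+3x+4y$ | $(1,-2)$ |

Substitution shows the following.

- **(a)** The graph of $h_i$ is the plane through $p_{i-1},p_i,p_{i+1}$.
- **(b)** $f_i(q_i)=w_i$ and $f_i(q_{i\pm1})=w_{i\pm1}+1$.
- **(c)** The vector $d_i$ points from $q_i$ into the open square, and $f_i$ strictly decreases in direction $d_i$.

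Let $\rho_i$ be the ray in the graph of $h_i$ that starts at $p_i$ and whose shadow has direction $d_i$.

**Claim 3.** *The three rays are pairwise disjoint, and $\rho_i$ meets the skew quadrilateral only in $p_i$.*

*Proof of Claim.* By (a), the graph of $h_i$ meets the quadrilateral only in the two sides at $p_i$. By (c), the ray $\rho_i$ meets the lines through these sides only in $p_i$. For $i=1,2$ the graphs of $h_i$ and $h_{i+1}$ meet in the line $p_ip_{i+1}$, so $\rho_i\cap\rho_{i+1}=\emptyset$. The graphs of $h_1$ and $h_3$ meet in the line $p_0p_2$. The ray $\rho_1$ crosses this line at $(\frac12,\frac12,0)$, and $\rho_3$ crosses it at $(\frac13,\frac13,0)$. △

*The fins.* Let $\varepsilon>0$ be small. For $i=1,2,3$ put
$$r_i^\pm=q_i+\varepsilon(q_{i\pm1}-q_i),\qquad s_i^\pm=q_i+2\varepsilon(q_{i\pm1}-q_i).$$
Let $t_i^\pm$ be the point where the ray from $s_i^\pm$ in direction $d_i$ meets the line $f_i=0$. By (c), the points $r_i^-,r_i^+,s_i^+,t_i^+,t_i^-,s_i^-$ are, in this order, the corners of a convex hexagon $D_i$. The $i$-th *fin* is the convex polytope
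$$K_i=\{(q,z): q\in D_i,\ |z-h_i(q)|\le\varepsilon f_i(q)\}.$$
Let $A_i$ be its top face, $C_i$ its bottom face, and $B_i$ its vertical face over $r_i^-r_i^+$. These faces are pairwise adjacent. In particular, $A_i$ and $C_i$ share the side over $t_i^-t_i^+$. Put $K_0=\emptyset$.

*The beams.* In the vertical face of $K_i$ over $s_i^\pm t_i^\pm$ let $T_i^\pm$ be the triangle spanned by the vertical side over $s_i^\pm$ and by the point of the graph of $h_i$ over $s_i^\pm+\varepsilon d_i$. Let $T_0^+=T_0^-$ be the triangle with corners $(0,0,\pm\varepsilon)$ and $(\varepsilon,\varepsilon,0)$. For $i=0,\dots,3$ the $i$-th *beam* is
$$L_i=\operatorname{conv}(T_i^+\cup T_{i+1}^-).$$

**Claim 4.** *For small $\varepsilon$, consecutive members of the cyclic sequence $L_0,K_1,L_1,K_2,L_2,K_3,L_3$ meet exactly in their common triangle, and all other pairs are disjoint.*

*Proof of Claim.* The fin $K_i$ lies in the slab between the parallel vertical planes of $T_i^-$ and $T_i^+$. The triangles $T_{i-1}^+$ and $T_{i+1}^-$ are close to $p_{i-1}$ and $p_{i+1}$. So they lie strictly outside this slab, beyond $T_i^-$ and $T_i^+$ respectively. Therefore
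$$K_i\cap L_{i-1}=T_i^-,\qquad K_i\cap L_i=T_i^+,\qquad L_{i-1}\cap L_i=\emptyset\qquad(i=1,2,3).$$
In the same way, the plane $x=y$ shows that $L_3\cap L_0=T_0^+$.

As $\varepsilon\to0$, the beam $L_i$ converges to the segment $p_ip_{i+1}$, and $K_i$ converges to a segment of $\rho_i$. By Claim 3, each remaining pair converges to a pair of disjoint compact sets. △

Remove from the boundary of each of the seven polytopes the relative interiors of its two triangles. This leaves seven annuli, which form a closed connected surface $\Sigma$ of Euler characteristic $0$. As $\Sigma$ is embedded in $\mathbb R^3$, it is a torus.

Let $\Pi_i$ be the vertical plane through $q_i$ and $q_{i+1}$. It supports $L_i$ and the fins attached to $L_i$. Put
$$U_i=\Pi_i\cap(K_i\cup L_i\cup K_{i+1})\subset\Sigma.$$

**Claim 5.** *For small $\varepsilon$, the set $U_i$ is a convex polygon. It shares a side with each of $A_j,B_j,C_j$ for $j\in\{i,i+1\}\setminus\{0\}$.*

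*Proof of Claim.* Parametrize $q_iq_{i+1}$ by arc length. The shadow of $U_i$ is a subsegment. Over it, $U_i$ consists of the points whose vertical distance from the line $p_ip_{i+1}$ is at most $\varepsilon\omega$, where $\omega$ is positive, continuous and piecewise linear. The pieces of $\omega$ come from $K_i$, $L_i$ and $K_{i+1}$. By (b), their slopes are
$$w_{i+1}-w_i+1,\qquad w_{i+1}-w_i+O(\varepsilon),\qquad w_{i+1}-w_i-1.$$
The first piece is absent for $i=0$, and the last is absent for $i=3$. The slopes strictly decrease. So $U_i$ is convex, and each piece gives one upper and one lower side of $U_i$. For the piece coming from $K_j$, these are sides of $A_j$ and $C_j$, and the vertical side of $U_i$ at that end is a side of $B_j$. △

Finally, $U_0$ and $U_3$ share the side from $(0,0,-\varepsilon)$ to $(0,0,\varepsilon)$. All other pairs $U_i,U_j$ have disjoint shadows, and Claim 4 excludes any further intersections among the thirteen panels. The panels $U_i$ and $B_i$ lie in distinct vertical planes, while $A_i$ and $C_i$ lie in two distinct non-vertical planes. So the system is proper. □

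### 4.1 Five Colors Suffice

The matching upper bound rests on work of Thomassen [14, 15]. We include the deduction for completeness.

**Proposition 10.** $\chi(1)\le5$.

*Proof.* By [14], a graph on the torus is 5-colorable unless it contains one of four graphs. Three of them contain $K_5$, which does not occur in the adjacency graph of a panel system [15, p. 98], see also [1]. The fourth is a 6-regular graph $T_{11}$ with eleven vertices.

Suppose that the adjacency graph of a toroidal polyhedron contains $T_{11}$. By Euler's formula, this subgraph triangulates the torus with 22 triangles. By Observation 1, the six neighbors in $T_{11}$ of a panel $v$ lie in a common halfspace of its plane. Identify $\mathbb R^3$ with the hyperplane $x_4=1$ of $\mathbb R^4$, and write this halfspace as $g_v\ge0$ for a linear form $g_v$. Put
$$S_v=\{p\in S^3: g_v(p)=0,\ g_u(p)\ge0\text{ for all six neighbors }u\text{ of }v\}.$$
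The lines through three sides of a convex polygon have no common point, not even at infinity. Hence $S_v$ is a convex spherical hexagon, and its sides come in the cyclic order of the neighbors of $v$.

If $uvw$ and $uvw'$ are the two triangles at the edge $uv$, then the corresponding side of $S_v$ is $\{g_u=g_v=0,\ g_w\ge0,\ g_{w'}\ge0\}$. This is also a side of $S_u$. So every triangle of $T_{11}$ gives a common corner of three hexagons. Their angles there are the pairwise angles of three arcs, and thus sum to at most $2\pi$. The sum of all angles is at most $44\pi$. But each of the eleven spherical hexagons has angle sum greater than $4\pi$, a contradiction. □

Propositions 4, 9 and 10 together prove Theorem 2.

## 5 The Number of Adjacencies

It remains to prove the upper bounds.

**Theorem 3.** *The adjacency graph of a system of $n$ panels has $O(n^{3/2})$ edges. Moreover, $\chi(g)=O(g^{1/3})$.*

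We use the following theorem. It removes a logarithmic factor from a bound of Marcus and Tardos [10].

**Theorem 11 (Janzer, Janzer, Methuku and Nagy [8]).** *Consider $n$ cyclically ordered subsets of an $n$-element set. If the common elements of any two appear in opposite cyclic orders, then the sum of their sizes is $O(n^{3/2})$.*

*Proof of Theorem 3.* The panels in any one plane have a planar adjacency graph. So at most $3n$ adjacent pairs are coplanar.

A *half-panel* is a pair $(P,H)$, where $H$ is a closed halfspace bounded by the plane of the panel $P$. Call $(P,H)$ and $(Q,H')$ *linked* if $P$ and $Q$ are adjacent and not coplanar, $Q\subset H$, and $P\subset H'$. By Observation 1, every remaining adjacency gives exactly one link. For each half-panel $(P,H)$, list the half-panels linked to it in the counterclockwise order of the shared sides around $P$, as seen from inside $H$.

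**Claim 6.** *Any three common entries of two lists appear in opposite cyclic orders.*

*Proof of Claim.* The two lists of one panel are disjoint, so the lists belong to half-panels $(P,H)$ and $(Q,H')$ with $P\ne Q$. Let the common entries be $(T_j,H_j)$ for $j=1,2,3$. Let $a_j$ and $b_j$ be the midpoints of the sides $T_j\cap P$ and $T_j\cap Q$. These are different sides of $T_j$.

All six points lie in each of $H,H',H_1,H_2,H_3$. By Observation 1, among the six points,

- the boundary of $H$ contains exactly $a_1,a_2,a_3$,
- the boundary of $H'$ contains exactly $b_1,b_2,b_3$,
- the boundary of $H_j$ contains exactly $a_j,b_j$.

So their convex hull is a 3-polytope with disjoint facets $a_1a_2a_3$ and $b_1b_2b_3$ and with edges $a_jb_j$. These edges are three disjoint arcs across the annulus between the two facets. Hence the two triangles are oppositely oriented when seen from inside the polytope. These orientations are the orders in the two lists. △

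Theorem 11, applied to the $2n$ lists, gives a constant $C$ such that every system of $n$ panels has at most $Cn^{3/2}$ adjacent pairs.

Suppose that a polyhedron of genus at most $g$ needs $k\ge8$ colors. Its adjacency graph has a subgraph of minimum degree at least $k-1$, say with $n$ vertices and $m$ edges. Then
$$\frac{(k-1)n}{2}\le m\le\min\{Cn^{3/2},\ 3n+6g\},$$
where the second bound comes from Euler's formula. The first bound gives $n\ge((k-1)/2C)^2$, and the second gives $(k-7)n\le12g$. Thus $k=O(g^{1/3})$. □

## 6 Conclusions

Convexity of the faces does not bound the number of colors that a polyhedron needs, and four colors fail as soon as there is a handle. Convexity does lower the order $g^{1/2}$ of the topological problem to at most $g^{1/3}$. The growth of $\chi(g)$ is still open, and the gap between Theorems 1 and 3 is wide. Is $\chi(g)$ bounded by a power of $\log g$? This would follow if $n$ panels could have only $n(\log n)^{O(1)}$ adjacent pairs. The densest published examples have $\Theta(n\log n)$ such pairs [1, 11].

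The faces added in Proposition 4 create short cycles in the adjacency graph. It would be interesting to know whether the entire adjacency graph of a polyhedron can have large girth and large chromatic number. Finally, we do not know the smallest genus in which six colors are needed.
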